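\documentclass[notitlepage,leqno,10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\title{Faddeev solitons of large charge on closed three-manifolds:\\ sharpness of the topological energy bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On a closed Riemannian three-manifold, the Faddeev energy of a map into the two-sphere is bounded below by an explicit function $\Lambda$ of its homotopy class. Ward asked how close the energy can come to this bound. We answer the question for large charge: for every closed oriented manifold, every metric and every value of the coupling, the least energy is $\Lambda+O(\Lambda^{3/4})$, uniformly over all homotopy classes. Moreover, the normalized fields of almost minimizers approach harmonic forms or first eigenforms of the curl operator, strongly in $L^2$. The proof rests on a quantitative approximation of arbitrary closed two-forms by pull-backs of the area form of the sphere.
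\end{abstract}

\begin{center}
{\bf AMS subject classification:} 58E20, 49J45, 55Q25, 53C43, 81T10.
\end{center}

\section{Introduction}

In this paper we determine, to leading order, the least Faddeev energy of maps from a closed three-manifold into $S^2$ in homotopy classes of large charge.

\medskip

We begin with the definition of the energy. Let $(M,g)$ be a smooth, closed, connected and oriented Riemannian three-manifold, and let $\omega$ be the area form of the unit sphere $S^2$. For a Lipschitz map $u:M\to S^2$ and a constant $\alpha\ge 0$, the \emph{Faddeev energy} is
\[
E_\alpha(u):=\int_M |u^*\omega|^2\,dv_g+\alpha\int_M|du|^2\,dv_g .
\]
The case $\alpha=0$ is known as the \emph{strong coupling limit}. Given a homotopy class $\h\in[M,S^2]$, we set
\[
I_\alpha(\h):=\inf\{E_\alpha(u)\;:\;u\in\h,\ u\text{ Lipschitz}\}.
\]
By mollification, smooth maps give the same infimum.

The model was proposed by Faddeev as a field theory with knotted solitons, see \cite{FN}. On $\R^3$ the least energy of a map with Hopf invariant $Q$ is comparable to $|Q|^{3/4}$. The lower bound is due to Vakulenko and Kapitanskii \cite{VK}, and the upper bound to Lin and Yang \cite{LY}, who also found minimizers for infinitely many $Q$. On closed manifolds, Auckly and Kapitanski \cite{AK} obtained minimizers in suitable classes of finite-energy maps. For the round sphere $S^3$, the stability and minimality of the Hopf map were studied in \cite{W1,SS1,SS2,GLZ}, and Wang and Zhang \cite{WZ} recently proved its minimality in the whole range of couplings in which it is stable.

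\medskip

On a closed manifold the natural lower bound depends on the \emph{primary invariant} $\eta(\h)\in H^2(M;\Z)$, the pull-back of the positive generator of $H^2(S^2;\Z)$. If $\eta(\h)$ is not a torsion class, we denote by $h_\h$ the harmonic form cohomologous to $u^*\omega$. If it is a torsion class, then $u^*\omega=dA$ for some one-form $A$, and the \emph{Hopf charge}
\[
Q(\h):=\frac1{16\pi^2}\int_M A\wedge dA
\]
depends only on $\h$. Let $\mu_+$ be the smallest positive eigenvalue, and $-\mu_-$ the largest negative one, of the curl operator $d\,*$ on exact two-forms. We define
\begin{equation}\label{eq:Lambda}
\Lambda(\h):=
\begin{cases}
\|h_\h\|_{L^2}^2 & \text{if $\eta(\h)$ is not torsion},\\[1mm]
16\pi^2\mu_\pm\,|Q(\h)| & \text{if $\eta(\h)$ is torsion and } \pm Q(\h)\ge0 .
\end{cases}
\end{equation}
Then $I_\alpha(\h)\ge\Lambda(\h)$. This is the topological bound of Speight and Svensson \cite{SS2}. In the torsion case it is an instance of the energy--helicity inequality of magnetohydrodynamics \cite{Wo,Ar}.

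The bound ignores the fact that pull-backs are very special two-forms: for smooth $u$, the field lines of $u^*\omega$ run along the level curves of $u$, so almost all of them are closed. Eigenfields of the curl operator, in contrast, may have chaotic field lines, even on a flat torus \cite{Do}. In \cite{W2} Ward asked how close the energy can come to the bound, for various manifolds and charges, and he studied the question in the strong coupling limit on $S^3$, $T^3$ and $S^2\times S^1$. Equality is known in special geometries, for instance for the Hopf map \cite{SS2}. For a general metric one obtains $I_\alpha\le C\Lambda$ in the classes with trivial primary invariant by packing small solitons, but to our knowledge the optimal constant was not known.

\medskip

The purpose of this work is to answer Ward's question for large charge, with no assumption on the manifold. Our main result is the following.

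\begin{thm}[Sharpness of the bound]\label{t:main}
There are constants $c,C>0$, depending only on $(M,g)$, such that for every $\alpha\geq0$ and every $\h\in[M,S^2]$, writing $\Lambda=\Lambda(\h)$,
\[
\Lambda+c\min\{\Lambda,\alpha\Lambda^{1/2}\}\;\le\; I_\alpha(\h)\;\le\;\Lambda+C(1+\Lambda^{3/4})+C\alpha\,(1+\Lambda^{1/2}).
\]
In particular, for fixed $\alpha$ one has $I_\alpha(\h_k)/\Lambda(\h_k)\to1$ along every sequence of distinct homotopy classes $\h_k$.
\end{thm}

\begin{rem}\label{r:exp}
For fixed $\alpha>0$, the theorem places $I_\alpha-\Lambda$ between multiples of $\Lambda^{1/2}$ and of $\Lambda^{3/4}$. The first order is attained on the round sphere, see Remark \ref{r:S3}. We do not know whether the exponent $3/4$ can be lowered for general metrics.
\end{rem}

We can also describe the fields of maps with nearly minimal energy. For $\Lambda(\h)>0$, let $\mathcal S(\h)$ be the single form $h_\h/\|h_\h\|_{L^2}$ in the non-torsion case. In the torsion case with $\pm Q(\h)>0$, let it be the $L^2$-unit sphere of the eigenspace of $d\,*$ with eigenvalue $\pm\mu_\pm$.

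\begin{thm}[Limit fields]\label{t:shape}
Fix $\alpha\ge0$. There is a constant $C$, depending only on $(M,g)$ and $\alpha$, such that the following hold whenever $\Lambda=\Lambda(\h)\ge1$.
\begin{enumerate}
\item[{\rm (i)}] If $u\in\h$ and $E_\alpha(u)\le I_\alpha(\h)+1$, then $\dist_{L^2}\big(\Lambda^{-1/2}u^*\omega,\mathcal S(\h)\big)\le C\Lambda^{-1/8}$.
\item[{\rm (ii)}] For every $\sigma\in\mathcal S(\h)$ there is $u\in\h$ with $E_\alpha(u)\le\Lambda+C\Lambda^{3/4}$ and $\|\Lambda^{-1/2}u^*\omega-\sigma\|_{L^2}\le C\Lambda^{-1/8}$.
\end{enumerate}
\end{thm}

\noindent{\bf Examples.} On the unit sphere $S^3$ one has $\mu_\pm=2$, so $I_\alpha=32\pi^2|Q|+O(|Q|^{3/4})$. On the cubic torus $\R^3/(2\pi\Z)^3$ one has $\mu_\pm=1$, and for maps with trivial primary invariant
\[
I_\alpha=16\pi^2|Q|+O(|Q|^{3/4}).
\]
Here the first eigenfields include the ABC fields, and by Theorem \ref{t:shape} (ii) all of them arise as limits, whether they are chaotic or not. For primary invariant $n\in\Z^3\setminus\{0\}$ on the same torus, $I_\alpha=8\pi|n|^2+O(|n|^{3/2})$, whatever the secondary invariant.

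\subsection*{Outline of the strategy}

Given a closed two-form $\beta$ and a large number $N$, we look for a map $u$ whose pull-back $u^*\omega$ is close to $N\beta$ in the strong $L^2$ sense. Near a point where $\beta\ne0$ the equation $u^*\omega=N\beta$ can be solved exactly. One writes $N\beta=dy_1\wedge dy_2$ and composes $y$ with a doubly periodic, area-preserving map from $\R^2$ to $S^2$. These local solutions oscillate on the scale $(N|\beta|)^{-1/2}$, and the difficulty is to join them across layers of that thickness. Done directly in $S^2$, this would require matching the level curves and keeping track of the quantized flux through every piece of the layers.

We avoid the matching by writing $u=[s_0:s_1]$, where $s_0,s_1$ are sections of a line bundle whose curvature is a multiple of $N\beta$. The curvature takes care of all the flux conditions, and sections can be cut off. What remains is to keep $s_0$ and $s_1$ from vanishing together. This is a condition of codimension four on a three-manifold, and we enforce it with uniform bounds by finitely many rounds of local perturbations. The zeros of $\beta$ are handled by letting the size of the patches be proportional to $|\beta|$. The result is Proposition \ref{p:approx}, which holds for every closed form and may be useful elsewhere. It fixes the Hopf charge up to an error $O(N)$, which is then removed at small cost.

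Two ingredients come from other contexts. The organization of the local perturbations in finitely many rounds follows Donaldson \cite{Don}. The description of a vector potential by a unit $\C^2$-valued function is that of spherical Clebsch variables. In \cite{CKPS} these are used to approximate a given potential; here we need to approximate its derivative.

\medskip

The paper is organized as follows. Section \ref{s:prel} contains preliminary material and the lower bounds. In Section \ref{s:local} we construct the local solutions, and in Section \ref{s:glue} we glue them. The main theorems are proved in Section \ref{s:pf}. The Appendix contains the construction of the periodic map.

\section{Preliminaries}\label{s:prel}

Unless stated otherwise, $c$ and $C$ are positive constants depending only on $(M,g)$. We write $\|\cdot\|$ for the $L^2$ norm and $B(p,r)$ for open geodesic balls. Recall the pointwise inequality $2|u^*\omega|\le|du|^2$.

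\subsection{Homotopy classes and lower bounds}

The group $\pi_3(S^2)=\Z$ acts on $[M,S^2]$ as follows. Take a representative $u$ which is constant on a ball, and replace it there by a map with the same boundary value and Hopf invariant $n$. We call the resulting class $n\cdot[u]$. For $\eta\in H^2(M;\Z)$ let $d(\eta)$ be the divisibility of $\eta$ modulo torsion, with $d(\eta)=0$ when $\eta$ is torsion.

\begin{pro}[Pontryagin \cite{Po}, see also \cite{AK}]\label{p:pont}
The action of $\Z$ on the set of homotopy classes with primary invariant $\eta$ is transitive, with stabilizer $2d(\eta)\Z$.
\end{pro}

When $\eta$ is torsion one has $Q(n\cdot\h)=Q(\h)+n$, since the inserted two-form has a potential supported in the ball. Hence a class is then determined by $\eta$ and $Q$. When $\eta$ is not torsion, $h_\h/(4\pi d(\eta))$ is a nonzero element of the lattice of harmonic forms with integer periods, so that
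\begin{equation}\label{eq:div}
d(\eta(\h))\le C\Lambda(\h)^{1/2}.
\end{equation}
It follows that for each $t>0$ there are only finitely many classes with $\Lambda(\h)\le t$.

For $\Lambda(\h)>0$, let $\Pi$ be the orthogonal projection onto the span of $\mathcal S(\h)$.

\begin{lem}\label{l:lower}
Let $\Lambda=\Lambda(\h)>0$, $u\in\h$ and $F=u^*\omega$. Then
\begin{equation}\label{eq:gap}
\|F\|^2-\Lambda\ge c\,\|F-\Pi F\|^2,
\end{equation}
and $E_\alpha(u)\ge\Lambda+c\min\{\Lambda,\alpha\Lambda^{1/2}\}$.
\end{lem}

\begin{proof}
In the non-torsion case $\Pi F=h_\h$, and \eqref{eq:gap} is an equality with $c=1$. In the torsion case, say with $Q>0$, decompose $F=\sum_\mu f_\mu$ with $d*f_\mu=\mu f_\mu$. Then $A=\sum\mu^{-1}*f_\mu$ is a potential of $F$, so $16\pi^2Q=\sum\mu^{-1}\|f_\mu\|^2$ and
\[
\|F\|^2-\Lambda=\sum_\mu\Big(1-\frac{\mu_+}{\mu}\Big)\|f_\mu\|^2 .
\]
The spectrum is discrete, so the coefficients with $\mu\ne\mu_+$ have a positive lower bound. This proves \eqref{eq:gap}. The case $Q<0$ is the same.

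If $\|F-\Pi F\|^2\ge\Lambda/2$, then \eqref{eq:gap} gives $E_\alpha(u)\ge(1+c)\Lambda$. Otherwise $\|\Pi F\|^2\ge\Lambda/2$. The form $\Pi F$ lies in one of three fixed finite-dimensional spaces of smooth forms, and therefore
\[
\|\Pi F\|^2=\la F,\Pi F\ra\le\|F\|_{L^1}\|\Pi F\|_{L^\infty}\le C\|F\|_{L^1}\|\Pi F\| .
\]
Hence $\|du\|^2\ge2\|F\|_{L^1}\ge c\Lambda^{1/2}$, and the conclusion follows.
\end{proof}

\subsection{Maps and sections of line bundles}

Let $\pi:S^3\subset\C^2\to\C P^1=S^2$ be the Hopf map and let $\lambda=\im\la dz,z\ra$, the Hermitian product being linear in the first variable. Then $\pi^*\omega=2\,d\lambda$. The differential of $\pi$ vanishes on $iz$ and doubles the length of the vectors which are orthogonal to both $z$ and $iz$.

Let $B$ be a smooth closed two-form, and let $\eta\in H^2(M;\Z)$ be such that the real class of $4\pi\eta$ is $[B]$. Then there is a Hermitian line bundle $L$ with $c_1(L)=\eta$, and a unitary connection $\nabla$ on $L$ with curvature $-\frac i2B$. This means that every local unit section $e$ satisfies
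\[
\nabla e=-\tfrac i2A\,e,\qquad dA=B,
\]
for a real one-form $A$.

\begin{lem}\label{l:sec}
Let $s=(s_0,s_1)$ be a Lipschitz section of $L\oplus L$ with $|s|=1$, and set
\[
u:=[s_0:s_1]:M\to S^2,\qquad a(s):=2\im\la\nabla s,s\ra .
\]
Then $u$ has primary invariant $\eta$, and
\[
u^*\omega=B+d\,a(s),\qquad |du|+|a(s)|\le4|\nabla s| .
\]
\end{lem}

\begin{proof}
We can view $s$ as a nowhere vanishing section of $u^*\mathcal O(-1)\otimes L$. Hence $u^*\mathcal O(1)\simeq L$, which is the first claim. Locally $s=z\,e$ with $z$ taking values in $S^3$. Then $u=\pi\circ z$, $\nabla s=(dz-\frac i2Az)\,e$ and $a(s)=2z^*\lambda-A$. The remaining claims follow from the above properties of $\pi$.
\end{proof}

We will also use unit sections $e$ of $L$ obtained by parallel transport along the rays from a point $p$. On a ball $B(p,r)$ of small radius they satisfy the standard estimate
\begin{equation}\label{eq:radial}
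|\nabla e|\le C\,r\sup_{B(p,r)}|B| .
\end{equation}

\subsection{A covering lemma}

We fix $r_0>0$ so small that all balls of radius at most $10r_0$ are convex and contained in normal charts with uniform bounds.

\begin{lem}\label{l:cover}
There is an integer $J=J(M,g)$ with the following property. Let $r:M\to(0,r_0]$ be $\frac1{100}$-Lipschitz and let $Z\subset M$ be compact. Then there are finitely many points $z_k\in Z$ such that the balls $B(z_k,r(z_k))$ cover $Z$, and the balls $B(z_k,2r(z_k))$ can be divided into $J$ families of pairwise disjoint balls.
\end{lem}

\begin{proof}
Choose a maximal set of points $z_k\in Z$ for which the balls $B(z_k,r(z_k)/3)$ are disjoint. For every $z\in Z$ there is $k$ with $\dist(z,z_k)<(r(z)+r(z_k))/3$. By the Lipschitz bound this implies $\dist(z,z_k)<r(z_k)$. If two of the doubled balls meet, the ratio of their radii is between $1/2$ and $2$. Comparing volumes, each doubled ball meets fewer than $J$ others, and a greedy colouring gives the families.
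\end{proof}

\section{Local solutions}\label{s:local}

In this section and in the next one, $\beta$ is a smooth closed two-form, $N\ge1$ is a real number and $\eta\in H^2(M;\Z)$. We assume that
\begin{equation}\label{eq:hyp}
|\beta|+|\nabla\beta|\le1\ \text{ on }M,\qquad 4\pi\eta=[N\beta]\ \text{ in }H^2(M;\R).
\end{equation}
We let $(L,\nabla)$ be the line bundle associated with $\eta$ and $B=N\beta$.

\subsection{The two scales}

We introduce the functions
\[
m(x):=|\beta(x)|+N^{-1/3},\qquad \ell(x):=\big(N\,m(x)\big)^{-1/2}.
\]
The first will be the size of the patches, the second the length on which the maps oscillate. Since $Nm^3\ge1$, we have
\begin{equation}\label{eq:scales}
m\le2,\qquad \ell\le m,\qquad |dm|\le1,\qquad |d\ell|=\frac{\ell\,|dm|}{2m}\le\frac12 .
\end{equation}
In particular, on $B(p,m(p)/2)$ the functions $m$ and $\ell$ are within a factor $2$ of their values at $p$.

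\subsection{Exact solutions on balls}

The planar model is given by the next lemma, which is proved in the Appendix.

\begin{lem}\label{l:model}
There is a locally Lipschitz map $\hat w:\R^2\to S^3$ such that the $\C^2$-valued one-form $D\hat w:=d\hat w-\frac i2\,y_1dy_2\,\hat w$ is bounded on $\R^2$ and satisfies $\la D\hat w,\hat w\ra=0$ almost everywhere.
\end{lem}

\begin{pro}\label{p:local}
There is $\delta\in(0,\min\{\frac1{100},\frac{r_0}2\})$, depending only on $(M,g)$, with the following property. For every $p\in M$ there is a Lipschitz section $s_p$ of $L\oplus L$ over $B(p,2\delta m(p))$ such that
\[
|s_p|=1,\qquad|\nabla s_p|\le C/\ell(p).
\]
If $m(p)\ge2N^{-1/3}$, then in addition $a(s_p)=0$.
\end{pro}

\begin{proof}
Write $m=m(p)$ and $\ell=\ell(p)$. If $m<2N^{-1/3}$, we take $s_p=(e,0)$ with $e$ as in \eqref{eq:radial}. Then
\[
|\nabla s_p|\le CNm^2=C(Nm^3)^{1/2}/\ell\le C/\ell .
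\]

Suppose now that $m\ge2N^{-1/3}$, so that $m/2\le|\beta(p)|\le m$. Let $\phi(x)=\exp_p(mx)$ for $|x|<r_0$, and write
\[
\tilde\beta:=m^{-3}\phi^*\beta=\iota_X(dx_1\wedge dx_2\wedge dx_3).
\]
The coefficients of $\tilde\beta$ are $m^{-1}\beta_{ij}(mx)$, where $\beta_{ij}$ are the coefficients of $\beta$ in normal coordinates. Hence $|X(0)|\in[\frac12,1]$ and $|dX|\le C$. We choose the axes so that $X(0)$ points in the positive $x_3$-direction. Then $X_3\ge\frac14$ and $|X|\le2$ on a ball of fixed radius.

If $\delta$ is small, the trajectory of $X$ through a point $x$ with $|x|<2\delta$ reaches the plane $\{x_3=0\}$ without leaving that ball. Call $P(x)$ the point where it does so. The map $P$ is smooth and $|dP|\le C$. Since $\iota_X\tilde\beta=0$ and $d\tilde\beta=0$, the form $\tilde\beta$ is invariant under the flow of $X$, and
\[
\tilde\beta=P^*\big(X_3(x_1,x_2,0)\,dx_1\wedge dx_2\big).
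\]
We define $y:B(p,2\delta m)\to\R^2$ by
\[
y:=(Nm^3)^{1/2}\,G\circ P\circ\phi^{-1},\qquad
G(x_1,x_2):=\Big(\int_0^{x_1}X_3(t,x_2,0)\,dt,\;x_2\Big).
\]
Then $y$ is a submersion, and
\[
dy_1\wedge dy_2=N\beta,\qquad |dy|\le C(Nm^3)^{1/2}m^{-1}=C/\ell .
\]
As $y_1dy_2$ is a potential of $N\beta$ on a ball, there is a unit section $e$ of $L$ with $\nabla e=-\frac i2y_1dy_2\,e$. We set $s_p:=(\hat w\circ y)\,e$. Then $\nabla s_p=y^*(D\hat w)\,e$, and both claims follow from Lemma \ref{l:model}.
\end{proof}

\section{Approximation of closed forms by pull-backs}\label{s:glue}

The aim of this section is to prove the following result, on which both main theorems depend. No assumption is made on the zeros of $\beta$ or on its field lines.

\begin{pro}\label{p:approx}
Let $\beta$, $N$ and $\eta$ satisfy \eqref{eq:hyp}. Then there are a Lipschitz map $u:M\to S^2$ with primary invariant $\eta$ and a bounded one-form $a$ such that
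\[
u^*\omega=N\beta+da,\qquad|du|\le CN^{1/2},
\]
and
\begin{equation}\label{eq:approx}
\int_M\big(N|\beta|+|da|\big)\,|da|\,dv_g\le CN^{3/2},\qquad
\int_M\big(N|\beta|+|da|\big)\,|a|\,dv_g\le CN .
\end{equation}
\end{pro}

\subsection{Cutting off the local solutions}

We apply Lemma \ref{l:cover} with $Z=M$ and $r=\delta m$. This gives an ordered covering of $M$ by balls $B_j=B(p_j,\delta m(p_j))$ with
\begin{equation}\label{eq:overlap}
\sum_j\Vol(B_j)\le J\Vol(M).
\end{equation}
We set
\[
\Sigma:=\bigcup_j\partial B_j,\qquad\rho:=\frac{\delta}{100}\,\ell,\qquad
\chi:=\min\Big\{1,\frac{\dist(\cdot,\Sigma)}{\rho}\Big\}.
\]
By \eqref{eq:scales}, $\rho$ is $\frac1{100}$-Lipschitz and $|d\chi|\le2/\rho$. For $x\notin\Sigma$ let $j(x)$ be the first index with $x\in B_j$. This is a locally constant function on $M\setminus\Sigma$. We define
\[
s^0(x):=\chi(x)\,s_{p_{j(x)}}(x)\ \text{ for }x\notin\Sigma,\qquad s^0:=0\ \text{ on }\Sigma .
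\]
By Proposition \ref{p:local}, $s^0$ is a Lipschitz section of $L\oplus L$ over $M$ with $|s^0|\le1$ and $|\nabla s^0|\le C/\rho$. It has unit length outside the compact set
\[
Z:=\{x\;:\;\dist(x,\Sigma)\le\rho(x)\}.
\]

\subsection{Removal of the zeros}

We next turn $s^0$ into a unit section by changing it only in the set
\[
T:=\{x\;:\;\dist(x,\Sigma)\le4\rho(x)\}.
\]

\begin{lem}\label{l:zeros}
There is a Lipschitz section $s$ of $L\oplus L$ with $|s|=1$ and $|\nabla s|\le C/\ell$ on $M$, and $s=s^0$ on $M\setminus T$.
\end{lem}

\begin{proof}
By Lemma \ref{l:cover} we cover $Z$ with balls $D_k=B(z_k,\rho_k)$, where $z_k\in Z$ and $\rho_k=\rho(z_k)$. We divide the indices into $J$ families $\mathcal K_1,\dots,\mathcal K_J$ such that in each family the doubled balls $2D_k$ are disjoint. For $x\in2D_k$ we have $\dist(x,\Sigma)\le3\rho_k\le4\rho(x)$, so $2D_k\subset T$.

Let $\theta_k$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $D_k$, supported in $2D_k$ and with $|d\theta_k|\le2/\rho_k$. By \eqref{eq:radial} there is a unit section $e_k$ of $L$ over $2D_k$ with
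\[
|\nabla e_k|\le CNm(z_k)\rho_k\le C/\rho_k .
\]
For $i=1,\dots,J$ we will define inductively
\[
s^i:=s^{i-1}+\sum_{k\in\mathcal K_i}\theta_k\,c_k\,e_k,\qquad c_k\in\C^2,\quad|c_k|\le\epsilon_i,
\]
in such a way that
\begin{equation}\label{eq:kappa}
|s^i|\ge\kappa_i\quad\text{on }D_k,\ \text{ for all }k\in\mathcal K_i .
\end{equation}
Here $\epsilon_1=\frac14$ and $\epsilon_{i+1}=\frac14\min\{\epsilon_i,\kappa_i\}$, and the numbers $\kappa_i\in(0,1)$ will depend only on $(M,g)$. Whatever the choice of the vectors $c_k$, we have $|s^i|\le2$ and $|\nabla s^i|\le C/\rho$ for all $i\le J$.

Suppose that $s^{i-1}$ and $\epsilon_i$ are given, and let $k\in\mathcal K_i$. On $D_k$ write $s^{i-1}=f\,e_k$, with $f:D_k\to\C^2=\R^4$. Then $|df|\le C/\rho_k$. Since $D_k$ is a convex three-dimensional ball of radius $\rho_k$, for each $\kappa\in(0,1)$ its image under $f$ is covered by $C\kappa^{-3}$ balls of radius $\kappa$. Consequently
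\[
\Vol_{\R^4}\big\{c\in\C^2\;:\;|f(x)+c|<\kappa\ \text{ for some }x\in D_k\big\}\le C\kappa^{-3}\kappa^4=C\kappa .
\]
We choose $\kappa_i$ so that $C\kappa_i$ is less than the volume of a ball of radius $\epsilon_i$ in $\R^4$. Then there is $c_k$ with $|c_k|\le\epsilon_i$ and $|f+c_k|\ge\kappa_i$ on $D_k$. The other terms of the $i$-th round vanish on $D_k$, so \eqref{eq:kappa} holds.

By the choice of the numbers $\epsilon_i$, we have $|s^J-s^i|\le\kappa_i/3$ for $i\geq 1$ and $|s^J-s^0|\le1/3$. Thus $|s^J|\ge\frac23\kappa_i$ on the balls of the $i$-th family, and $|s^J|\ge\frac23$ outside $Z$. It follows that $|s^J|\ge c$ on $M$, and $s:=s^J/|s^J|$ has the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{p:approx}}

Let $s$ be given by Lemma \ref{l:zeros}, and let $u=[s_0:s_1]$ and $a=a(s)$. By Lemma \ref{l:sec}, $u$ has primary invariant $\eta$ and $u^*\omega=N\beta+da$. Moreover
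\begin{equation}\label{eq:point}
|du|+|a|\le C(Nm)^{1/2},\qquad N|\beta|+|da|\le CNm .
\end{equation}
Let $T'$ be the union of those closed balls $\overline{B_j}$ for which $m(p_j)<2N^{-1/3}$. Near each point of the open set $M\setminus(T\cup T')$, the section $s$ coincides with some $s_{p_j}$ with $m(p_j)\ge2N^{-1/3}$. Hence $a$ and $da$ vanish on this set. In view of \eqref{eq:point} and of $m\le2$, both inequalities in \eqref{eq:approx} follow once we show that
\begin{equation}\label{eq:bad}
\int_{T\cup T'}m^{3/2}\,dv_g\le CN^{-1/2}.
\end{equation}

On $T'$ we have $m\le3N^{-1/3}$, which gives the required bound for this set. Next, $T$ is the union of the sets
\[
T_j:=\{x\;:\;\dist(x,\partial B_j)\le4\rho(x)\}.
\]
Write $m_j=m(p_j)$ and $\ell_j=\ell(p_j)$. For $x\in T_j$, by \eqref{eq:scales},
\[
|m(x)-m_j|\le\dist(x,p_j)\le\delta m_j+\tfrac{\delta}{25}\,m(x).
\]
So $m(x)$ and $\ell(x)$ are within a factor $2$ of $m_j$ and $\ell_j$. Therefore $T_j$ is contained in the shell
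\[
\big\{x\;:\;|\dist(x,p_j)-\delta m_j|\le\tfrac{\delta}{10}\,\ell_j\big\},
\]
whose volume is at most $Cm_j^2\ell_j$. We obtain
\[
\int_{T_j}m^{3/2}\,dv_g\le Cm_j^{7/2}\ell_j=CN^{-1/2}m_j^3\le CN^{-1/2}\Vol(B_j).
\]
Summing over $j$ and using \eqref{eq:overlap} we get \eqref{eq:bad}, and the proof is complete. \qed

\section{Proof of the main theorems}\label{s:pf}

Proposition \ref{p:approx} prescribes only the primary invariant of the map. The next lemma allows us to reach a given homotopy class.

\begin{lem}\label{l:class}
Given $K\ge1$ there are $N_K$ and $C_K$ with the following property. Let $N\ge N_K$, let $u:M\to S^2$ satisfy $|du|\le KN^{1/2}$, and let $n$ be an integer with $|n|\le KN$. Then there is a Lipschitz map $v\in n\cdot[u]$ such that $|dv|\le C_KN^{1/2}$ and $v=u$ outside a set of volume at most $C_KN^{-1/2}$.
\end{lem}

\begin{proof}
Let $r=N^{-1/2}$. The manifold contains at least $cN^{3/2}$ disjoint balls of radius $2r$, so for large $N$ we can choose $|n|$ of them. Their total volume is at most $CKN^{-1/2}$.

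In each of these balls, using normal coordinates, we compose $u$ with the map $x\mapsto2(|x|-r)_+\,x/|x|$. This map has bounded Lipschitz constant and is homotopic to the identity relative to the boundary. The composition is equal to a constant $q$ on $\{|x|\le r\}$.

Fix a smooth map $\psi$ from the unit ball to $S^2$ which is constant near the boundary and has Hopf invariant $\operatorname{sign}n$. On $\{|x|\le r\}$ we replace the constant by $R\,\psi(x/r)$, where $R\in SO(3)$ takes the boundary value of $\psi$ to $q$. The resulting map $v$ has the stated properties.
\end{proof}

\begin{pro}\label{p:upper}
There is $\Lambda_0=\Lambda_0(M,g)\geq 1$ such that, if $\Lambda=\Lambda(\h)\ge\Lambda_0$ and $\sigma\in\mathcal S(\h)$, then some $v\in\h$ satisfies
\[
|dv|\le C\Lambda^{1/4},\qquad\|v^*\omega\|^2\le\Lambda+C\Lambda^{3/4},\qquad\|v^*\omega-\Lambda^{1/2}\sigma\|^2\le C\Lambda^{3/4}.
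\]
\end{pro}

\begin{proof}
The form $\sigma$ is a unit vector in one of three fixed finite-dimensional spaces of smooth closed forms. Hence $|\sigma|+|\nabla\sigma|\le C_0$, with $C_0\geq1$ depending only on $(M,g)$. We set
\[
\beta:=\sigma/C_0,\qquad N:=C_0\Lambda^{1/2},\qquad\eta:=\eta(\h).
\]
In the non-torsion case $N\beta=h_\h$, and in the torsion case $\beta$ is exact. In both cases \eqref{eq:hyp} holds. Let $u$ and $a$ be given by Proposition \ref{p:approx}. By the first inequality in \eqref{eq:approx},
\begin{equation}\label{eq:uest}
\|u^*\omega\|^2\le\Lambda+CN^{3/2},\qquad\|u^*\omega-\Lambda^{1/2}\sigma\|^2\le CN^{3/2}.
\end{equation}

We claim that $\h=n\cdot[u]$ for an integer $n$ with $|n|\le CN$. In the non-torsion case, Proposition \ref{p:pont} allows us to take $0\le n<2d(\eta)$, and the claim follows from \eqref{eq:div}. In the torsion case $n=Q(\h)-Q([u])$. If $\pm Q(\h)>0$, the one-form $\gamma=\pm\mu_\pm^{-1}*\beta$ satisfies $d\gamma=\beta$ and
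\[
N^2\int_M\gamma\wedge\beta=\pm\mu_\pm^{-1}\Lambda=16\pi^2Q(\h).
\]
Since $N\gamma+a$ is a potential of $u^*\omega$, an integration by parts gives
\[
16\pi^2Q([u])=16\pi^2Q(\h)+2N\int_Ma\wedge\beta+\int_Ma\wedge da .
\]
By the second inequality in \eqref{eq:approx} the last two terms are $O(N)$, and the claim is proved.

If $\Lambda_0$ is large, Lemma \ref{l:class} now gives $v\in\h$ with $|dv|\le CN^{1/2}$, which differs from $u$ only on a set of volume at most $CN^{-1/2}$. On that set $|v^*\omega|+N|\beta|\le CN$. Hence \eqref{eq:uest} also holds for $v$, with a larger constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The lower bound is trivial if $\Lambda=0$, and is contained in Lemma \ref{l:lower} otherwise. For $\Lambda\ge\Lambda_0$, the map $v$ of Proposition \ref{p:upper} satisfies
\[
E_\alpha(v)\le\Lambda+C\Lambda^{3/4}+C\alpha\Lambda^{1/2}.
\]
There are only finitely many classes with $\Lambda<\Lambda_0$. Fixing a smooth map in each of them, we obtain the upper bound for these classes after enlarging $C$. For the same reason $\Lambda(\h_k)\to\infty$ along every sequence of distinct classes, which gives the last statement.
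\end{proof}

\begin{proof}[Proof of Theorem \ref{t:shape}]
Let $u$ be as in (i) and let $F=u^*\omega$. By Theorem \ref{t:main} and \eqref{eq:gap},
\[
0\le\|F\|^2-\Lambda\le C\Lambda^{3/4},\qquad\|F-\Pi F\|^2\le C\Lambda^{3/4}.
\]
In the non-torsion case $\Pi F=h_\h\in\Lambda^{1/2}\mathcal S(\h)$, and (i) follows. In the torsion case,
\[
\dist_{L^2}\big(F,\Lambda^{1/2}\mathcal S(\h)\big)\le\|F-\Pi F\|+\big|\|\Pi F\|-\Lambda^{1/2}\big|
\le2\|F-\Pi F\|+\big(\|F\|^2-\Lambda\big)^{1/2},
\]
and the right-hand side is at most $C\Lambda^{3/8}$. Dividing by $\Lambda^{1/2}$ we obtain (i).

Statement (ii) is Proposition \ref{p:upper} when $\Lambda\ge\Lambda_0$. For the finitely many remaining classes it holds with any fixed representative, after enlarging $C$.
\end{proof}

\section{Appendix: proof of Lemma \ref{l:model}}

We first construct a doubly periodic Lipschitz map $w:\R^2\to S^2$ such that
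\begin{equation}\label{eq:w}
w^*\omega=dy_1\wedge dy_2\quad\text{almost everywhere.}
\end{equation}
Let $\mathcal Q=[-1,1]^2$, and let $\zeta:\R/8\Z\to\partial\mathcal Q$ be a counterclockwise parametrization by arclength. In the coordinates $y=r\zeta(t)$, $0\le r\le1$, one has $dy_1\wedge dy_2=r\,dr\wedge dt$. Define
\[
w_0(r\zeta(t)):=\Big(r\sqrt{2-r^2}\cos\frac{\pi t}4,\;r\sqrt{2-r^2}\sin\frac{\pi t}4,\;1-r^2\Big).
\]
This is the concentric map from the square to the disc \cite{SC}, followed by Lambert's equal-area map. It is a bi-Lipschitz homeomorphism from $\mathcal Q$ onto the closed upper hemisphere, and
\[
w_0^*\omega=2r\,dr\wedge\frac\pi4\,dt=\frac\pi2\,dy_1\wedge dy_2 .
\]
The group $\Gamma$ generated by the reflections in the sides of $\mathcal Q$ acts simply transitively on the squares of the corresponding tiling of the plane. Let $\tau$ be the reflection of $S^2$ in the equator. For $y\in\mathcal Q$ and $\gamma\in\Gamma$ we set $w_0(\gamma y)=w_0(y)$ if $\gamma$ preserves the orientation, and $w_0(\gamma y)=\tau w_0(y)$ otherwise. Since $w_0(\partial\mathcal Q)$ is the equator, this defines a Lipschitz map on $\R^2$. It is $(4\Z)^2$-periodic and has Jacobian $\pi/2$ almost everywhere. Then $w(y):=w_0(\sqrt{2/\pi}\,y)$ satisfies \eqref{eq:w}.

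\medskip

Next we lift $w$. As the plane is contractible, $w$ has a continuous lift to $S^3$. We approximate it within distance $1/2$ by a smooth $\C^2$-valued map, project this map orthogonally onto the complex line $w(y)$, and normalize. The result is a locally Lipschitz map $z:\R^2\to S^3$ with $\pi\circ z=w$.

By \eqref{eq:w}, the locally bounded one-form $2z^*\lambda-y_1dy_2$ is closed. It is therefore equal to $d\varphi$ for a locally Lipschitz function $\varphi$. The map $\hat w:=e^{-i\varphi/2}z$ is again a lift of $w$, and $2\hat w^*\lambda=y_1dy_2$. Together with $|\hat w|=1$, this gives $\la D\hat w,\hat w\ra=0$. So $D\hat w$ is the horizontal part of $d\hat w$, and $|D\hat w|=\frac12|dw|$ is bounded. \qed

\begin{rem}\label{r:S3}
Place the origin at a vertex of $\mathcal Q$. The orientation-preserving elements of $\Gamma$ are then the maps $y\mapsto\pm y+4j$ with $j\in\Z^2$, and $w_0$ identifies the quotient of the plane by these maps with $S^2$, in a bi-Lipschitz way. Multiplication by a positive integer $k$ descends to a map $\Phi_k:S^2\to S^2$ with $\Phi_k^*\omega=k^2\omega$ and $|d\Phi_k|\le Ck$.

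On the unit sphere $S^3$, the map $u=\Phi_k\circ\pi$ has $|Q|=k^4$ and $\|u^*\omega\|^2=32\pi^2k^4=\Lambda$. Hence $I_\alpha\le\Lambda+C\alpha\Lambda^{1/2}$ for these charges, and the order of the lower bound in Theorem \ref{t:main} cannot be improved in general.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ar} V. I. Arnold, {\it The asymptotic Hopf invariant and its applications,} Selecta Math. Soviet., Vol. 5, (1986), 327--345.

\bibitem{AK} D. Auckly, L. Kapitanski, {\it Analysis of $S^2$-valued maps and Faddeev's model,} Comm. Math. Phys., Vol. 256, (2005), 611--620.

\bibitem{CKPS} A. Chern, F. Kn\"oppel, U. Pinkall, P. Schr\"oder, {\it Inside fluids: Clebsch maps for visualization and processing,} ACM Trans. Graph., Vol. 36, Num. 4, (2017).

\bibitem{Do} T. Dombre, U. Frisch, J. M. Greene, M. H\'enon, A. Mehr, A. M. Soward, {\it Chaotic streamlines in the ABC flows,} J. Fluid Mech., Vol. 167, (1986), 353--391.

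\bibitem{Don} S. K. Donaldson, {\it Symplectic submanifolds and almost-complex geometry,} J. Differential Geom., Vol. 44, (1996), 666--705.

\bibitem{FN} L. Faddeev, A. J. Niemi, {\it Stable knot-like structures in classical field theory,} Nature, Vol. 387, (1997), 58--61.

\bibitem{GLZ} A. Guerra, X. Lamy, K. Zemas, {\it Global minimality of the Hopf map in the Faddeev--Skyrme model with large coupling constant,} preprint.

\bibitem{LY} F. Lin, Y. Yang, {\it Existence of energy minimizers as stable knotted solitons in the Faddeev model,} Comm. Math. Phys., Vol. 249, (2004), 273--303.

\bibitem{Po} L. Pontryagin, {\it A classification of mappings of the three-dimensional complex into the two-dimensional sphere,} Mat. Sbornik, Vol. 9, (1941), 331--363.

\bibitem{SC} P. Shirley, K. Chiu, {\it A low distortion map between disk and square,} J. Graphics Tools, Vol. 2, (1997), 45--52.

\bibitem{SS1} J. M. Speight, M. Svensson, {\it On the strong coupling limit of the Faddeev--Hopf model,} Comm. Math. Phys., Vol. 272, (2007), 751--773.

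\bibitem{SS2} J. M. Speight, M. Svensson, {\it Some global minimizers of a symplectic Dirichlet energy,} Q. J. Math., Vol. 62, (2011), 737--745.

\bibitem{VK} A. F. Vakulenko, L. V. Kapitanskii, {\it Stability of solitons in $S^2$ in the nonlinear $\sigma$-model,} Sov. Phys. Dokl., Vol. 24, (1979), 433--434.

\bibitem{WZ} G. Wang, M. Zhang, {\it The sharp curl-Sobolev inequality,} preprint arXiv:2607.23827, (2026).

\bibitem{W1} R. S. Ward, {\it Hopf solitons on $S^3$ and $\R^3$,} Nonlinearity, Vol. 12, (1999), 241--246.

\bibitem{W2} R. S. Ward, {\it Hopf solitons on compact manifolds,} J. Math. Phys., Vol. 59, (2018), 022904.

\bibitem{Wo} L. Woltjer, {\it A theorem on force-free magnetic fields,} Proc. Nat. Acad. Sci. U.S.A., Vol. 44, (1958), 489--491.

\end{thebibliography}

\end{document}
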